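\documentclass{amsproc}
\usepackage{amssymb,amsmath}

\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\cH{{\mathcal H}}
\def\cR{{\mathcal R}}
\def\cS{{\mathcal S}}
\def\Vol{{\rm Vol}}
\def\vol{{\rm vol}}
\def\hgt{{\rm ht}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Universality of $h^*$-Polynomials of Lattice Polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Scott's inequality tells which quadratic polynomials are $h^*$-polynomials
of lattice polytopes. We prove that no efficiently checkable
characterization exists in large degree. In every sufficiently large fixed
dimension, and also without restriction on the dimension, recognizing
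$h^*$-polynomials is NEXP-complete, hence unconditionally not in NP. More
precisely, the sets of parameters for which a polynomial family $h(N,t)$
yields an $h^*$-polynomial are exactly the sets of natural numbers accepted
in nondeterministic time polynomial in $N$.
\end{abstract}

\maketitle

\section{Introduction}

Let $P\subset\R^n$ be an $n$-dimensional polytope with vertices in $\Z^n$,
and let $\N=\{0,1,2,\ldots\}$. By theorems of Ehrhart \cite{Eh} and Stanley
\cite{St1},
\[h^*_P(t)=\sum_i h_i^*t^i:=(1-t)^{n+1}\sum_{k\geq0}|kP\cap\Z^n|\,t^k\]
is a polynomial with coefficients in $\N$. Given $n$, it carries the same
information as the Ehrhart polynomial. Its value at $1$ is the normalized
volume $\Vol(P)=n!\,\vol(P)$. Its degree $d$ is called the degree of $P$,
and $(n+1-d)P$ is the first multiple of $P$ with an interior lattice point.
The polytopes of degree $0$ are the basic simplices, i.e. the lattice
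simplices with $\Vol=1$ (see \cite{BN}).

We write $\cH_n$ for the set of $h^*$-polynomials of $n$-dimensional lattice
polytopes and $\cH$ for the union of these sets. Passing to the standard
pyramid of height one over $P$ preserves $h_P^*$, so
$\cH_n\subseteq\cH_{n+1}$.

\medskip

Scott \cite{Sc} determined $\cH_2$ in 1976. Treutlein \cite{Tr} extended
Scott's inequality to polytopes of degree $2$ in any dimension, and Henk and
Tagami \cite{HT} showed that there is no further condition:

\begin{theorem}[Scott, Treutlein, Henk--Tagami]\label{deg2}
Let $a,b\in\N$. Then $1+at+bt^2\in\cH$ if and only if $b=0$, or
$a\leq3b+3$, or $(a,b)=(7,1)$.
\end{theorem}

In higher degree many necessary conditions are known. Haase, Nill and Payne
\cite{HNP} proved Batyrev's conjecture that the volume is bounded in terms
of the degree and the leading coefficient. Stapledon \cite{Sta} found
infinite families of linear inequalities. Balletti and Higashitani \cite{BH}
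obtained Scott's inequality from the sole assumption $h_3^*=0$, and Tsuchiya
\cite{Ts} recently proved analogues for trinomials. Behind this work stands
the question whether $\cH$ and $\cH_n$ can be characterized, one of the main
open problems of Ehrhart theory \cite[Question 1.1]{BH}.

We show that these sets are as complicated as they could be. A set
$X\subseteq\N$ belongs to the class NE if a nondeterministic Turing machine
accepts it in time polynomial in the number $N$ itself, that is, in time
$2^{O(\log N)}$. By Jones and Selman \cite{JS}, the sets of positive
integers in NE are exactly the spectra of first-order sentences.

\begin{theorem}\label{main}
For a set $X\subseteq\N$ the following are equivalent:
\begin{enumerate}
\item[$(1)$] $X$ belongs to {\rm NE}.
\item[$(2)$] There is $h\in\Q[x,t]$ such that
$X=\{N\in\N : h(N,t)\in\cH\}$.
\item[$(3)$] There are $h\in\Q[x,t]$ and $n\in\N$ such that
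$X=\{N\in\N : h(N,t)\in\cH_n\}$.
\end{enumerate}
In this case one polynomial $h$ serves in $(2)$ and, for all sufficiently
large $n$, in $(3)$.
\end{theorem}

The substance is that $(1)$ implies $(2)$ and $(3)$. The converse is a
search through all candidate polytopes, whose dimension is controlled by the
following result \cite{Ni}.

\begin{theorem}[Nill]\label{nill}
A lattice polytope $P$ of degree $d$ and positive dimension
$n\geq(\Vol(P)-1)(2d+1)$ is a standard pyramid over a lattice polytope of
dimension $n-1$.
\end{theorem}

For $f$-vectors of polytopes, Sj\"oberg and Ziegler \cite{SZ} and Nevo
\cite{Ne} proposed semialgebraicity and computational complexity as tests
for the existence of a good characterization. For $h^*$-polynomials we can
now determine the complexity. Polynomials are given by their lists of
coefficients, written in binary.

\begin{coro}\label{nexp}
There is a number $n_0$ such that membership in each of the following sets
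is {\rm NEXP}-complete:
\[\cH,\qquad \cH_n\ \ (n\geq n_0),\qquad
\{h\in\cH:\deg h\leq d\}\ \ (d\geq n_0).\]
In particular, none of these sets lies in {\rm NP} or in {\rm coNP}.
\end{coro}

Indeed, by padding there is a NEXP-complete set $X$ in NE, and
$N\mapsto h(N,t)$ is a polynomial time reduction. Membership in NEXP is
shown at the beginning of Section 3. The last assertion follows from
${\rm NP}\neq{\rm NEXP}$ \cite{Co}; note that
${\rm NEXP}\subseteq{\rm coNP}$ would give ${\rm NP}={\rm coNP}={\rm NEXP}$.

No unproved hypothesis enters here. Thus in large degree Theorem \ref{deg2}
has no analogue made of finitely many polynomial inequalities, congruences,
divisibility conditions or bounds of Macaulay type. This remains so if one
allows existentially quantified integer parameters of polynomial size.

\begin{coro}
There is $h\in\Q[x,t]$ such that $h(N,t)$ is an $h^*$-polynomial if and only
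if a projective plane of order $N$ exists. The same holds with Hadamard
matrices in place of projective planes.
\end{coro}

Both objects can be guessed and verified in time polynomial in $N$.

\begin{coro}
For $d$ sufficiently large, no algorithm decides whether a given
$h\in\Q[x,t]$ of degree at most $d$ in $t$ satisfies $h(N,t)\in\cH$ for all
$N\in\N$.
\end{coro}

To see this, apply Theorem \ref{main} to the set of numbers $2^e(2m+1)$ such
that the $e$-th Turing machine does not halt within $m$ steps, and consider
the polynomials $h(2^e(2x+1),t)$.

\medskip

The difficulty in Theorem \ref{main} is to recover a computation from a
polytope of which only the $h^*$-polynomial is known. We use polynomials
with many gaps. The gaps force the polytope to be a Cayley polytope with
three-dimensional fibres, and the blocks between the gaps then prescribe,
with high precision, the mixed volumes of a fixed number of polytopes in
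$\R^3$. These mixed volumes in turn force the edge slopes of certain
polygons to spell out an accepting computation. Section 2 provides the
tools, and Section 3 puts them together.

\section{Preparations}

\subsection*{Gaps and Cayley structures}

We place $P$ at height one in $\R^{n+1}$, denote the height function by
$\hgt$, and let $C=\R_{\geq0}P$. If $\Lambda\subseteq\Z^{n+1}$ is a
sublattice containing the vertices of $P$ and $g$ is a coset of $\Lambda$ in
$\Z^{n+1}$, we put
\[h_g(t):=(1-t)^{n+1}\sum_{x\in C\cap g}t^{\hgt(x)}.\]
Then $h_P^*=\sum_gh_g$, and $h_\Lambda$ is the $h^*$-polynomial of $P$ with
respect to $\Lambda$.

For simplices, the truncation statement (3) of the next lemma is due to
Higashitani \cite{Hi}. For $k=1$ it follows from the theorem of Hofscheier,
Katth\"an and Nill on spanning polytopes \cite{HKN}.

\begin{lemma}\label{gap}
Let $k\geq1$ and $h^*_{k+1}=\cdots=h^*_{2k}=0$. Let $\Lambda$ be generated
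by the lattice points of $C$ of height at most $k$. Then:
\begin{enumerate}
\item[$(1)$] The $h_g$ are polynomials with coefficients in $\N$, and
$h_g(1)$ is independent of $g$.
\item[$(2)$] No $h_g$ has $k$ consecutive zero coefficients between two
nonzero ones.
\item[$(3)$] $h_\Lambda=h^*_0+h_1^*t+\cdots+h^*_kt^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ring $R=\C[C\cap\Z^{n+1}]$, graded by height, is Cohen--Macaulay
\cite{Ho}. Hence it is a finite free module over the polynomial ring $S$
generated by $n+1$ general linear combinations of the vertex monomials. The
span $R_g$ of the monomials from $C\cap g$ is a graded direct summand. So it
is free, and $h_g$ counts the elements of a homogeneous basis by degree. Any
$R_g$ embeds in any other by multiplication with a monomial. Thus all ranks
agree, which proves (1).

Let $A$ be the $S$-module generated by $R_{\leq k}$. By assumption it
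contains $R_{\leq2k}$, so it is a ring. Let $K$ be the fraction field of
$S$. Then $KA$ is a domain of finite dimension over $K$, hence a field. It
therefore contains all Laurent monomials from $\Lambda$.

Suppose that $R_g$ has a basis element of degree at most $m$, but none in
the degrees $m+1,\ldots,m+k$. Let $U$ be the $S$-span of the basis elements
of degree at most $m$. It contains all elements of $R_g$ of degree at most
$m+k$. So $U$ contains a monomial, and $AU\subseteq U$. Consequently $KU$
contains every monomial from $g$, and $R_g$ has no further basis elements.
This proves (2). Taking $g=\Lambda$ and $m=k$ we get $\deg h_\Lambda\leq k$.
The other cosets have no points in $C$ of height at most $k$, and (3)
follows.
\end{proof}

Next we need a criterion for a Cayley decomposition. In contrast to the
general one in \cite{HNP}, it prescribes the fibre.

\begin{lemma}\label{cayley}
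Let $P$ have degree at most $3$, and let $v_1,v_2,v_3$ be linearly
independent lattice vectors with $7v_i\in P-P$. Then the projection along
their span maps $P$ onto a basic simplex of the quotient lattice.
\end{lemma}

\begin{proof}
Denote the projection by a bar and put $m=n-3=\dim\bar P$. Choose $y_i\in P$
with $y_i+7v_i\in P$, and let $z=(y_1+y_2+y_3)/7$. Then $\hgt(z)=3/7$ and
$z+D\subset C$, where $D=\sum_i[0,v_i]$. Assume that $\bar P$ is not a basic
simplex. We claim that $\bar z+\bar C^\circ$ contains a lattice point
$\bar x$ of height at most $m$.

\smallskip
\textbf{Case 1:} Every primitive facet functional $u$ of $\bar C$ is at most
$1$ on $\bar P$.

As $\bar P$ has positive degree, $\bar C^\circ$ contains a lattice point
$\bar x$ of height at most $m$. It satisfies $u(\bar x-\bar z)\geq4/7$ for
all $u$.

\smallskip
\textbf{Case 2:} Some primitive facet functional is at least $2$ at a vertex
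of $\bar P$.

This vertex and $m$ independent vertices of the facet, together called
$p_0,\ldots,p_m$, generate a proper sublattice. Each of its cosets contains
exactly one point $\bar z+\sum_a\alpha_ap_a$ with all $\alpha_a\in(0,1]$. As
the coset varies, $\alpha_a$ is equidistributed modulo $1$ on a translate of
a subgroup of $\R/\Z$, say of order $o_a$. So the mean of $\alpha_a$ is at
most $(o_a+1)/(2o_a)$. The coordinates of a lattice point in the basis
$(p_a)$ have an integral sum, so at least two of the $o_a$ exceed $1$. Hence
one of our points has height at most $\frac37+(m+1)-\frac12<m+1$, and the
claim is proved.

\smallskip
Write $\bar x=\bar z+\bar y$ with $y\in C^\circ$. The parallelepiped
$y+z+D\subset C^\circ$ lies in the fibre over $\bar x$, and so it contains a
lattice point. This point has height at most $n-3$, which is impossible in
degree at most $3$.
\end{proof}

\subsection*{From $h^*$-polynomials to mixed volumes}

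We use McMullen's theorem \cite{Mc}: if $\varphi$ is a valuation on lattice
polytopes in $\R^3$ that is invariant under lattice translations, then
$\varphi(y_1K_1+\cdots+y_rK_r)$ is a polynomial of degree at most $3$ in
$y\in\N^r$. In particular $|(\sum y_iK_i)\cap\Z^3|$ is such a polynomial,
the \emph{enumerator} of $K_1,\ldots,K_r$. Its cubic part is
$\vol(\sum y_iK_i)$.

Write $|k|$ for the sum of the coordinates of $k$. For a polynomial
$\varphi(k)=\sum_{|\alpha|\leq3}c_\alpha\prod_i\binom{k_i}{\alpha_i}$ in $m$
variables we have
\begin{equation}\label{series}
(1-t)^{m+3}\sum_{k\in\N^m}\varphi(k)t^{|k|}
=\sum_\alpha c_\alpha t^{|\alpha|}(1-t)^{3-|\alpha|}.
\end{equation}
The right side has degree at most $3$, constant term $\varphi(0)$ and cubic
coefficient $-\varphi(-1,\ldots,-1)$. Its value at $1$ depends only on the
cubic part of $\varphi$.

Fix $r\geq1$ and put
\[p=127,\quad w_i=7(2p)^i,\quad J=\{0,\ldots,p-1\}^{r+1},\quad
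w(j)=\sum_{i=0}^rj_iw_i.\]
The numbers $w(j)$, $j\in J$, are distinct multiples of $7$. Call
$F\in\Q[y_1,\ldots,y_r]$ \emph{admissible} if it has degree $3$ and
nonnegative coefficients, and $F(y,0,\ldots,0)=(y+1)^3$. Let $\|F\|$ be its
largest coefficient and $F_3$ its cubic part. For a positive integer
$\lambda$ define
\begin{align*}
f(y_0,\ldots,y_r)&:=F(y_0+\lambda y_1,\lambda y_2,\ldots,\lambda y_r),\\
f_j(t)&:=(1-t)^{r+4}\sum_{k\in\N^{r+1}}f(j+pk)\,t^{|k|},\\
H_{F,\lambda}(t)&:=\sum_{j\in J}t^{w(j)}f_j(t).
\end{align*}
By \eqref{series}, $H_{F,\lambda}$ is a polynomial in $t$, $\lambda$ and the
coefficients of $F$.

\begin{prop}\label{transfer}
There are constants $n_r$ and $c_r$, depending only on $r$, such that for
every admissible $F$ the following holds.
\begin{enumerate}
\item[$(1)$] If $F$ is the enumerator of $r$ lattice polytopes in $\R^3$,
then $H_{F,\lambda}\in\cH_{n_r}$.
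\item[$(2)$] If $\lambda\geq c_r\|F\|$ and $H_{F,\lambda}\in\cH$, then there
are polytopes $K_1,\ldots,K_r\subset\R^3$ such that all coefficients of
$\vol(\sum y_iK_i)-F_3(y)$ have absolute value at most $c_r\|F\|/\lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) If $F$ is the enumerator of $K_1,\ldots,K_r$, then $\dim K_1=3$, and $f$
is the enumerator of $K_0'=K_1$ and $K_i'=\lambda K_i$, $1\leq i\leq r$. Let
$I$ be a disjoint union of sets $I_0,\ldots,I_r$ with $|I_i|=pw_i$. Put
$P_a=pK_i'$ for one distinguished element $a=a(i)$ of each $I_i$, and
$P_a=\{0\}$ for the other $a\in I$. Let $P\subset\R^I\times\R^3$ be the
convex hull of the sets $\{e_a\}\times P_a$. We use the lattice generated by
$\Z^I\times\Z^3$ and the vectors $(\frac1p\sum_{a\in I_i}e_a,0)$. The sum of
the coordinates in $\R^I$ is an integral height function, and $P$ is a
lattice polytope of dimension $n_r:=|I|+2$ at height one.

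The lattice points of $C$ lie over the points of $\R^I$ with coordinates
$j_i/p+k_a$ for $a\in I_i$, where $j\in J$ and $k\in\N^I$. Such a point has
height $w(j)+|k|$, and the fibre of $C$ over it is
$\sum_i(j_i+pk_{a(i)})K_i'$. Each of the $|I|-r-1$ undistinguished
coordinates contributes a factor $(1-t)^{-1}$ to the Ehrhart series. Hence
$h_P^*=H_{F,\lambda}$.

\medskip

(2) Let $h^*_P=H_{F,\lambda}$, where the dimension $n$ of $P$ is arbitrary.
Implied constants depend only on $r$. We have $f(j)>0$ for $j\in J$.
Moreover $F_3(1,\ldots,1)\geq1$, so for large $c_r$
\begin{equation}\label{top}
f(-1,\ldots,-1)=-\lambda^3F_3(1,\ldots,1)+O(\|F\|\lambda^2)\neq0.
\end{equation}

\smallskip
\textbf{Step 1:} Every block $t^{w(j)}f_j$ comes from one coset.

Different blocks are separated by at least three zero coefficients. Apply
Lemma \ref{gap} with $k=3$, and let $G=\Z^{n+1}/\Lambda$. Every $h_g$ is
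supported in one block, and $h_g(1)=h_\Lambda(1)=f_0(1)$. By \eqref{series}
all $f_j(1)$ are equal. So each block is a single $h_g$.

Let $\hgt(g)$ be the least height of a point of $C\cap g$. This is a
subadditive function on $G$, and it maps $G$ bijectively onto $w(J)$. Define
$g_i$ by $\hgt(g_i)=w_i$. For $0\leq i\leq r+1$ the set
$G_i=\{g:\hgt(g)<w_i\}$ has $p^i$ elements, all of height less than $w_i/2$.
It is therefore a subgroup. Since $p$ is prime, $g_i$ generates
$G_{i+1}/G_i$. Hence $j\mapsto g(j):=\sum j_ig_i$ is a bijection $J\to G$.
We have $\hgt(g(j))\leq w(j)$, and both sides have the same sum over $J$.
Thus equality holds throughout, and
\[h_{g(j)}=t^{w(j)}f_j.\]
Let $E_j$ be the set of points of $C\cap g(j)$ of height $w(j)$. Then
\[|E_j|=f(j),\qquad E_j+E_{j'}\subseteq E_{j+j'}\quad\text{if }j+j'\in J.\]
Let $\epsilon_0,\ldots,\epsilon_r\in J$ be the unit vectors, and choose
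$b_i\in E_{\epsilon_i}$.

\smallskip
\textbf{Step 2:} $P$ is long in three directions.

Put $T=w_0P-b_0$, so that $0\in T$. For $m<p$ the set
$mT\cap\Lambda=E_{m\epsilon_0}-mb_0$ has $(m+1)^3$ elements. The $27$ points
of $2T\cap\Lambda$ are not collinear. Otherwise at least $13$ of them would
lie in $2\Lambda$, whereas $|T\cap\Lambda|=8$.

Suppose that $20T\cap\Lambda$ spans only a plane, and let $\Lambda'$ be the
set of points of $\Lambda$ in this plane. Then $2T$ contains a basic
triangle of $\Lambda'$, so $4T$ contains representatives of the four classes
of $\Lambda'/2\Lambda'$. Send each $x\in20T\cap\Lambda$ to $(x+y)/2$, where
$y$ is the representative of its class. This map to $12T\cap\Lambda$ is at
most four-to-one. But $21^3>4\cdot13^3$.

So there are linearly independent $v_1,v_2,v_3\in20T\cap\Lambda$. Let
$E=E_{\epsilon_1}$. It has $(\lambda+1)^3$ elements, and a translate of
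$E\cup(E+v_i)$ lies in $E_{20\epsilon_0+\epsilon_1}$. Hence $E$ splits into
at most $(\lambda+21)^3-(\lambda+1)^3$ arithmetic progressions with
difference $v_i$. For large $c_r$ one of them has more than $7w_1$ terms.
Since $E\subset w_1P$, we get $7v_i\in P-P$.

\smallskip
\textbf{Step 3:} The $E_j$ are the lattice points of Minkowski sums.

With respect to $\Lambda$ the polytope $P$ has degree at most $3$. Let $L$
be the span of the $v_i$, and denote the projection along $L$ by a bar. By
Lemma \ref{cayley} we may identify $\bar\Lambda$ with $\Z^{n-2}$ so that
$\bar P$ is the convex hull of the unit vectors. Let $P_a$ be the face of
$P$ over the $a$-th unit vector. Every vertex of $P$ lies in some $P_a$.
Therefore the fibre of $C$ over $\nu\in\R_{\geq0}^{n-2}$ is
$C_\nu=\sum_a\nu_aP_a$, and it has height $|\nu|$.

Let $j^*=(p-1,\ldots,p-1)$, and write the image of the coset $g(j^*)$ as
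$\nu+\Z^{n-2}$ with $\nu\in[0,1)^{n-2}$. Translate each $P_a$ into $L$ by
one of its vertices, and apply McMullen's theorem to the valuation
$K\mapsto|(C_\nu+K)\cap g(j^*)|$ on polytopes in $L$. It shows that
$|C_{\nu+k}\cap g(j^*)|$ is a polynomial of degree at most $3$ in
$k\in\N^{n-2}$. By \eqref{series}, $\deg h_{g(j^*)}\leq|\nu|+3$. By
\eqref{top} this degree equals $w(j^*)+3$, so $|\nu|\geq w(j^*)$.

The point $(p-1)\sum_i\bar b_i$ lies in $\nu+\N^{n-2}$ and has height
$w(j^*)$. It must therefore be $\nu$. It follows that
$\sum j_i\bar b_i\in[0,1)^{n-2}$ for every $j\in J$. Thus all of $E_j$ lies
over this one point. With $K_i':=C_{\bar b_i}-b_i\subset L$ we obtain
\[\Big|\Big(\sum_{i=0}^rj_iK_i'\Big)\cap\Lambda\Big|=f(j)
\qquad\text{for all }j\in J.\]

\smallskip
\textbf{Step 4:} Comparison of volumes.

Identify $(L,L\cap\Lambda)$ with $(\R^3,\Z^3)$. The polytope $20K_0'$
contains $0,v_1,v_2,v_3$, so $60K_0'$ contains a fundamental domain of
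$\Z^3$. For every polytope $Y$ this gives $|Y\cap\Z^3|\leq\vol(Y+60K_0')$
and $\vol(Y)\leq|(Y+60K_0')\cap\Z^3|$. Hence, for $y\in\{0,1,2,3\}^r$,
\[f(0,y)\leq\vol\Big(60K_0'+\sum_{i=1}^ry_iK_i'\Big)\leq f(120,y).\]
Both bounds are $\lambda^3F_3(y)+O(\|F\|\lambda^2)$. The middle term is a
polynomial of degree at most $3$ in $y$ with cubic part
$\vol(\sum_{i\geq1}y_iK_i')$. By interpolation, the polytopes
$K_i=K_i'/\lambda$ have the required property.
\end{proof}

\subsection*{Slopes of polygons}

We normalize mixed volumes $V$ in $\R^2$ and $\R^3$ so that on segments they
give the absolute value of the determinant. A vector $v$ as an argument of
$V$ stands for $[0,v]$. For their standard properties see \cite{Sch}.

Let $K$ be a polygon in the $(x,z)$-plane, possibly degenerate. The measure
$\mu_K^+$ on $\R$ assigns to $\xi$ the horizontal length of the upper edge
of $K$ with slope $\xi$, and $\mu_K^-$ does the same for lower edges. A
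non-vertical segment is both an upper and a lower edge. These measures are
additive under Minkowski addition. Put $T_s(x,z)=(x,z+sx)$ and
\[\tau_k(\xi)=\max(0,k-|\xi|),\qquad
m_K(\zeta)=\int\tau_1(\xi-\zeta)\,d\mu_K^+(\xi).\]
Part (2) of the following lemma is a stability version of Minkowski's
inequality.

\begin{lemma}\label{slopes}
Let $K$ and $L$ be polygons.
\begin{enumerate}
\item[$(1)$] The second difference $V(K,T_{s+3}L)-2V(K,T_sL)+V(K,T_{s-3}L)$
equals
\[\sum_\pm\iint\tau_3(\xi-\eta-s)\,d\mu_K^\pm(\xi)\,d\mu_L^\pm(\eta).\]
\item[$(2)$] If $K$ and $L$ have the same horizontal width, then for all
$\zeta\in\R$
\[\big(m_K(\zeta)-m_L(\zeta)\big)^2\leq2\big(2V(K,L)-V(K,K)-V(L,L)\big).\]
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\phi_K^\pm(\eta)=\max_K\pm(z-\eta x)$ is piecewise linear with
second derivative $\mu_K^\pm$. If $l$ and $l'$ are the lengths of the left
and right vertical edges of $L$, the usual formula for the mixed area reads
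\[V(K,L)=\sum_\pm\int\phi_K^\pm\,d\mu_L^\pm+l'\max_Kx-l\min_Kx.\]
The shear $T_s$ shifts $\mu_L^\pm$ by $s$ and preserves $l$ and $l'$. This
gives (1).

For (2), translate $L$ so that both polygons have the same range of $x$, and
put $\psi_\pm=\phi_K^\pm-\phi_L^\pm$. Then $\psi_\pm'$ has compact support.
The vertical edges cancel, and integration by parts yields
\[2V(K,L)-V(K,K)-V(L,L)=-\sum_\pm\int\psi_\pm\,d(\mu_K^\pm-\mu_L^\pm)
=\sum_\pm\int(\psi_\pm')^2.\]
Now apply the Cauchy--Schwarz inequality to
$m_K(\zeta)-m_L(\zeta)=\int_\zeta^{\zeta+1}\psi_+'-\int_{\zeta-1}^\zeta\psi_+'$.
\end{proof}

\subsection*{Computations as words}

It is well known that computations can be encoded by fixed local rules whose
only input is a size; compare \cite{JS} and \cite{GI}. We need an encoding
in which, moreover, the numbers of pairs of letters reveal nothing about the
computation.

A \emph{rule system} consists of a finite alphabet $\Sigma$, a letter
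$\alpha\in\Sigma$, a polynomial $M\in\Z[N]$, a finite set $\cS\subset\Z[N]$
containing $0$ and $1$, and relations $\cR_\sigma\subseteq\Sigma^2$ for
$\sigma\in\cS$. We require that $\cR_0$ is equality and that $0\leq\sigma<M$
for large $N$. For a given large $N$, a word $(z_x)_{-M\leq x<M}$ is
\emph{legal} if $z_0=\alpha$ and $(z_x,z_{x+\sigma})\in\cR_\sigma$ whenever
$\sigma\in\cS$ and both positions exist.

\begin{lemma}\label{words}
For every $X$ in {\rm NE} there is a rule system such that, for large $N$, a
legal word exists if and only if $N\in X$. For the large $N\in X$ the legal
words can be chosen with the following properties.
\begin{enumerate}
\item[$(1)$] For $\sigma\in\cS$, the letters at the positions $\pm\sigma$
and $\pm M-\sigma$, as far as these exist, do not depend on $N$.
\item[$(2)$] For $\sigma\in\cS$ and $c,c'\in\Sigma$, the number of $x$ with
$(z_x,z_{x+\sigma})=(c,c')$ is a polynomial in $N$.
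\end{enumerate}
\end{lemma}

\begin{proof}
Take a nondeterministic one-tape machine that accepts $X$, written in unary,
in polynomial time, and that rests on the first cell after accepting. Let
$W$ be a sufficiently high power of $N$. As in the proof of the Cook--Levin
theorem \cite{Si}, $N\in X$ if and only if there is a $W\times W$ table with
end marks in every row, the initial configuration in the first row, the
accepting state at a fixed place of the last row, and only permitted
$2\times3$ windows.

Number the entries row by row. For $0\leq x<\ell:=W^2-W-2$ let $\gamma_x$ be
the window formed by the entries $x,x+1,x+2$ and those $W$ places further. A
window running across the end of a row only has to copy the end marks
downwards. The conditions on the table, together with the agreement of
overlapping windows, take the form
\begin{equation}\label{table}
(\gamma_x,\gamma_{x+1})\in\cR',\qquad(\gamma_x,\gamma_{x+W})\in\cR'',\qquad
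\gamma_x\in\Gamma_i\ \text{ for }x\in I_i.
\end{equation}
Here $\Gamma$ is a fixed finite alphabet, $\cR',\cR''\subseteq\Gamma^2$ and
$\Gamma_i\subseteq\Gamma$ are fixed, and $I_1=\{0\},I_2,\ldots,I_m$ are
consecutive intervals which partition $\{0,\ldots,\ell-1\}$ and whose
endpoints are polynomials in $N$.

Let $\Sigma$ consist of $\Gamma$, a blank, and new letters
$\beta_1,\ldots,\beta_{m+1},\beta_1',\ldots,\beta_m'$. Put $\alpha=\beta_1$
and $M=5\ell^3$. The rules are:
\begin{enumerate}
\item[(a)] If $z_y=\beta_1$ and $x$ is an endpoint of $I_i$, then
$z_{y+5x}=\beta_i$.
\item[(b)] If $z_y=\beta_i$, then
$z_{y+5}\in\{\beta_i,\ldots,\beta_{m+1}\}$.
\item[(c)] If $z_y=\beta_i$ with $i\leq m$, then $z_{y+1}=\beta_i'$. If
$z_y=\beta_i'$, then $z_{y+1}\in\Gamma_i$.
\item[(d)] Two letters of $\Gamma$ at distance $5$ form a pair in $\cR'$,
and at distance $5W$ a pair in $\cR''$.
\end{enumerate}
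They define $\cS$ and the $\cR_\sigma$. All $\sigma\in\cS$ are less than
$5\ell$, and all except $1$ are multiples of $5$. In a legal word, (a) and
(b) force $z_{5x}=\beta_i$ for $x\in I_i$. By (c) and (d), the letters
$\gamma_x=z_{5x+2}$ then satisfy \eqref{table}, so $N\in X$.

Conversely, let $(\gamma_x)$ satisfy \eqref{table}. For $x\in I_i$ write
$\beta_i,\beta_i',\gamma_x$ at the positions $5x,5x+1,5x+2$. Write
$\beta_{m+1}$ at $5x$ for all $x\geq\ell$, and blanks elsewhere. This word
is legal. We pad it to achieve (2).

A \emph{domino} is a pair $(c,c')\in\cR_\sigma$ placed at distance
$\sigma\neq0$, where $c'\in\Gamma$, and either $\sigma=1$ and $c$ is some
$\beta_i'$, or $\sigma\neq1$ and $c\in\Gamma$. There is a fixed number $D$
of types $(\sigma,c,c')$ of dominoes, and each occurs at most $\ell$ times.
Overwriting blanks, insert dominoes until each type occurs exactly $\ell$
times. Then insert single letters until each letter of $\Gamma$ occurs
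exactly $(2D+1)\ell$ times. Let every inserted piece start at a position
congruent to $2$ modulo $5$, and keep it at distance more than $5\ell$ from
the other pieces, from $[-M,5\ell]$ and from $M$. There are $O(\ell)$
pieces, so there is enough room. The word stays legal and satisfies (1).

Every letter now occurs a polynomial number of times; for $\beta_i'$ this
number is $|\Gamma_i|\ell$. Two non-blank letters at a distance
$\sigma\in\cS\setminus\{0\}$ either form a domino or are both among the
letters $\beta_i,\beta_i'$ of the unpadded word. Pairs of the second kind
are counted by intersections of intervals with polynomial endpoints. So (2)
holds for non-blank $c,c'$. The counts involving the blank follow by
subtraction, because the first $5\ell$ positions are blank and the last
$5\ell$ positions carry a fixed periodic pattern.
\end{proof}

\section{The Proof of the Main Theorem}

We first show that $(2)$ and $(3)$ imply $(1)$. Let $h$ be a polynomial of
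degree $d$ with coefficients in $\N$, and let $v=h(1)$. By Theorem
\ref{nill}, $h\in\cH$ if and only if $h\in\cH_{v(2d+1)}$. So it suffices to
accept $\cH_n$ in nondeterministic time polynomial in $n$ and $v$. This also
gives the upper bound in Corollary \ref{nexp}.

An $n$-dimensional polytope with $h_P^*=h$ has at most $n+1+h_1^*\leq n+v$
vertices. Choose a simplex of maximal volume among those spanned by vertices
of $P$, and bring it into Hermite normal form. The points of $P$ have
barycentric coordinates in $[-1,1]$, so $P\subset[-nv,nv]^n$. We guess the
vertices and build a placing triangulation, rejecting as soon as the
normalized volume exceeds $v$. Then we decompose $C$ into at most $v$
half-open simplicial cones \cite{KV} and list the at most $v$ lattice points
of their fundamental parallelepipeds. Their heights give $h_P^*$. All this
takes polynomial time.

\medskip

Now let $X$ belong to NE. We look for $h$ and $n$ such that
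\begin{equation}\label{goal}
N\in X\ \Longrightarrow\ h(N,t)\in\cH_n,\qquad\qquad
h(N,t)\in\cH\ \Longrightarrow\ N\in X.
\end{equation}
This will prove all remaining assertions. For empty $X$ take $h=0$.
Otherwise $X'=\{2^e(2N+1):N\in X,\ e\in\N\}$ is infinite and belongs to NE.
If $h'$ satisfies \eqref{goal} for $X'$ and all large $N$, then for a large
$e$ the polynomial $h'(2^e(2x+1),t)$ satisfies it for $X$ and all $N$. Hence
we may assume that \emph{$X$ is infinite and $N$ is large}. Fix a rule
system as in Lemma \ref{words}.

\medskip

\textbf{Step 1:} The zonotopes of a word.

Let $N\in X$, and let $z$ be the word chosen in Lemma \ref{words}. Consider
the three families of vectors
\[a_s=(1,0,s),\qquad b_s=(0,1,s),\qquad u_s=(1,-1,s).\]
The \emph{frame} consists of $e_1=a_0$, $e_2=b_0$, $e_3$ and the vectors
\[a_{\pm20M+\rho}\quad(\rho=-3,0,3),\qquad\quad
u_{20\sigma+\rho}\quad(\sigma\in\cS,\ \rho=0,3,6,9).\]
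For $c\in\Sigma$ let $\Xi_c$ be the multiset to which each position
$-M\leq x<M$ contributes two elements:
\[20x-3,\ 20x+3\quad\text{if }z_x=c,\qquad\qquad
20x,\ 20x\quad\text{if }z_x\neq c.\]
Put $A_c=\sum_{\xi\in\Xi_c}[0,a_\xi]$ and
$B_c=\sum_{\xi\in\Xi_c}[0,b_\xi]$. The \emph{model} is the list consisting
of the cube $Q=[0,1]^3$ in first place, the segments $[0,v]$ for $v$ in the
frame, and all $A_c$ and $B_c$. Its length $r$ does not depend on $N$.

We claim that the coefficients of the enumerator of the model are
polynomials in $N$. By Stanley's formula \cite{St2}, the number of lattice
points in a lattice zonotope is $\sum_Im(I)$. Here $I$ runs through the
subfamilies of at most three generators, and $m(I)$ is the greatest common
divisor of the maximal minors of $I$. For our vectors:
\begin{itemize}
\item $m(\{a_\xi,b_\eta,u_s\})=|\xi-\eta-s|$;
\item $m(I)=|\xi-\eta|$ if $I$ consists of two vectors of one family, with
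indices $\xi$ and $\eta$, and at most one vector of another family;
\item in all other cases, including those with $e_3\in I$, the number $m(I)$
is $0$ or $1$ and does not depend on the indices.
\end{itemize}
We have $|\Xi_c|=4M$, and the absolute value of a polynomial in $N$ is a
polynomial for large $N$. So only two kinds of sums remain to be examined.

The first is $\sum_{\xi\in\Xi_c}|\xi-s|$, where $s=20x+\rho$,
$|\rho|\leq12$, and $x$ is one of $\pm\sigma$, $\pm M-\sigma$. A position
$y\neq x$ contributes $2|20y-s|$, whatever its letter. The contribution of
$x$ is constant by Lemma \ref{words}\,(1).

The second is $\sum_{\xi\in\Xi_c,\,\eta\in\Xi_{c'}}|\xi-\eta-s|$, where
$s=20\sigma+\rho$ and $0\leq\rho\leq9$. A pair of positions $(x,y)$ with
$x-y\neq\sigma$ contributes $4|20(x-y)-s|$, since its four numbers
$\xi-\eta-s$ have the same sign. The contribution of a pair with
$x-y=\sigma$ depends only on $\rho$ and the two letters. By Lemma
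\ref{words}\,(2) the total is a polynomial. This proves the claim.

Let $F_N\in\Q[N][y_1,\ldots,y_r]$ be the polynomial that equals the
enumerator of the model for all large $N\in X$. It is defined for every $N$.
Since $X$ is infinite, $F_N$ is admissible for all large $N$. We put
\[h(N,t):=H_{F_N,N^q}(t),\]
where the integer $q$ will be chosen large. The first implication in
\eqref{goal} holds with $n=n_r$ by Proposition \ref{transfer}\,(1).

\medskip

\textbf{Step 2:} Recovering the frame.

From now on $N$ is any large number with $h(N,t)\in\cH$. We write
$x\approx y$, and call $x-y$ \emph{negligible}, if
$|x-y|\leq N^{O(1)-\delta q}$, where $\delta>0$ and the implied constant
depend only on the rule system and the polynomial $F_N$. Only finitely many
such constants will occur. So we can fix $q$ so large that all negligible
quantities below tend to zero as $N\to\infty$.

Proposition \ref{transfer}\,(2) gives a polytope $\tilde K\subset\R^3$ for
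each place $K$ in the list of the model. Their volume polynomial differs
negligibly from the cubic part of $F_N$. A polynomial identity that holds
for infinitely many $N$ holds for all $N$. Therefore:

\smallskip
$(*)$ \emph{Suppose that an affine linear equation between mixed volumes,
with coefficients polynomial in $N$, holds in the models of all large
elements of $X$. Then the polytopes $\tilde K$ satisfy it up to a negligible
error.}
\smallskip

We now modify these polytopes while preserving $(*)$. Translations are
irrelevant. Since $\vol(\tilde Q)\approx1$, John's theorem provides a volume
preserving linear map after which $\tilde Q$ contains a ball whose radius is
an absolute constant. By monotonicity, the bound
$V(\tilde K,\tilde Q,\tilde Q)\leq N^{O(1)}$ shows that every $\tilde K$ has
diameter at most $N^{O(1)}$. Changes by a negligible Hausdorff distance
therefore preserve $(*)$.

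If $K$ is a frame segment, then $V(\tilde K,\tilde K,\tilde Q)\approx0$. So
all triangles in $\tilde K$ have negligible area. If a point of $\tilde K$
has distance $\varepsilon$ from a longest chord, it spans with this chord a
triangle of area at least $\varepsilon^2/2$. We may thus replace $\tilde K$
by that chord. For $K=[0,v]$ write it as $[0,\tilde v]$, where $\tilde v$ is
determined up to sign.

We have $|\det(\tilde e_1,\tilde e_2,\tilde e_3)|\approx1$. The linear map
sending $\tilde e_i$ to $e_i$ has norm at most $N^{O(1)}$ and determinant
$\approx\pm1$, so we may assume $\tilde e_i=e_i$. The mixed volumes
$V(\,\cdot\,,e_i,e_j)$ now measure the widths in the coordinate directions.
By $(*)$ we may therefore project $\tilde A_c$ into the plane $x_2=0$ and
$\tilde B_c$ into the plane $x_1=0$. For the same reason the coordinates of
each $\tilde v$ agree with those of $v$ up to signs and negligible errors.

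Choose the first coordinates of all $\tilde a_s$ and $\tilde u_s$ positive.
After reflections in the second and third coordinates we have
$\tilde u_3\approx u_3$. The relations
\[V(\tilde u_s,\tilde u_3,e_3)\approx0,\qquad
V(\tilde u_s,\tilde u_3,e_2)\approx|s-3|,\qquad
V(\tilde a_s,\tilde u_3,e_2)\approx|s-3|\]
then fix all remaining signs, because $|s+3|$ and $|s-3|$ differ by at least
$2$ for integers $s\neq0$. So $\tilde v\approx v$, and we may assume that
\emph{$\tilde v=v$ for every vector of the frame}.

\medskip

\textbf{Step 3:} Every position carries a letter.

The map $\pi_s(x_1,x_2,x_3)=(x_1+x_2,\,x_3+sx_2)$ is a lattice projection
along $u_s$. Hence $V(K,L,u_s)=V(\pi_sK,\pi_sL)$, and $V(K,e_3,u_s)$ is the
horizontal width of $\pi_sK$. We identify each of the planes $x_2=0$ and
$x_1=0$ with $\R^2$ by means of $\pi_0$. Then $\pi_s$ is the identity on the
first plane and the shear $T_s$ on the second.

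Let $A=\sum_cA_c$ and $B=\sum_cB_c$, define $\tilde A$ and $\tilde B$
likewise, and put
\[Z_\pm=[0,a_{\pm20M-3}]+(2|\Sigma|-2)[0,a_{\pm20M}]+[0,a_{\pm20M+3}].\]
In the model, a position $x$ contributes to $A$ and to $B$ the slopes
$20x\pm3$ once each and the slope $20x$ with multiplicity $2|\Sigma|-2$,
whatever its letter. Therefore
\[\pi_0A=\pi_0B,\qquad\pi_{20}(A+Z_+)=\pi_{20}(B+Z_-).\]
The vectors $u_0$ and $u_{20}$ belong to the frame. Let $(K,L)$ be one of
the two pairs of polygons
\[(\tilde A,\ \tilde B),\qquad(\tilde A+Z_+,\ T_{20}\tilde B+Z_-).\]
By $(*)$ we have $2V(K,L)-V(K,K)-V(L,L)\approx0$, and the horizontal widths
of $K$ and $L$ are at least $1$ and differ negligibly. Dilate $L$ by a
factor $\approx1$ to make them equal. Lemma \ref{slopes}\,(2) now gives,
uniformly in $\zeta$,
\[m_{\tilde A}(\zeta)\approx m_{\tilde B}(\zeta),\qquad
m_{\tilde A}(\zeta)+m_{Z_+}(\zeta)\approx
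m_{\tilde B}(\zeta-20)+m_{Z_-}(\zeta).\]

Take $\zeta=20x\pm3$ with $-M\leq x<M$. Then $m_{Z_+}(\zeta)=0$, and
$m_{Z_-}(\zeta)=1$ for $x=-M$. All terms are nonnegative. We pass from $x$
to $x+1$ fewer than $2M$ times, so the accumulated error is negligible. Thus
$m_{\tilde A}(\zeta)$ and $m_{\tilde B}(\zeta)$ are at least $1/2$ for all
these $\zeta$. Put $\kappa=1/(2|\Sigma|)$. For each position $x$ we can
choose letters $c(x)$ and $c'(x)$ with
\begin{equation}\label{mass}
\begin{aligned}
\mu^+_{\tilde A_{c(x)}}\big((20x+2,\,20x+4)\big)&\geq\kappa,\\
\mu^+_{\tilde B_{c'(x)}}\big((20x-4,\,20x-2)\big)&\geq\kappa.
\end{aligned}
\end{equation}

\medskip

\textbf{Step 4:} These letters form a legal word.

For polygons $K$ in the plane $x_2=0$ and $L$ in the plane $x_1=0$ put
\[\Delta_s(K,L)=V(K,L,u_{s+3})-2V(K,L,u_s)+V(K,L,u_{s-3}).\]
This is the second difference computed in Lemma \ref{slopes}\,(1). For $s=3$
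and $s=20\sigma+6$ with $\sigma\in\cS$ it involves only vectors of the
frame.

Let $(c',c)\notin\cR_\sigma$. In the model, two slopes $\xi\in\Xi_c$ and
$\eta\in\Xi_{c'}$ with $|\xi-\eta-20\sigma-6|<3$ would have the form
$\xi=20(x+\sigma)+3$ and $\eta=20x-3$. This would mean
$(z_x,z_{x+\sigma})=(c',c)$, which is excluded. So
$\Delta_{20\sigma+6}(A_c,B_{c'})=0$, and by $(*)$
\[\Delta_{20\sigma+6}(\tilde A_c,\tilde B_{c'})\approx0.\]
If we had $c'(x)=c'$ and $c(x+\sigma)=c$ for some $x$, then this number
would be at least $\kappa^2$ by \eqref{mass}, since $\tau_3\geq1$ on
$(-2,2)$. Hence $(c'(x),c(x+\sigma))\in\cR_\sigma$ whenever both positions
exist. For $\sigma=0$ this says $c'(x)=c(x)$. So the word $(c(x))$ obeys all
relations $\cR_\sigma$.

Finally let $c\neq\alpha$. In the model $\Xi_c$ misses the interval $(0,6)$,
so $\Delta_3(A_c,e_2)=0$ and $\Delta_3(\tilde A_c,e_2)\approx0$. On the
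other hand $\Delta_3(\tilde A_{c(0)},e_2)\geq\kappa$ by \eqref{mass}. Thus
$c(0)=\alpha$.

We have found a legal word, and Lemma \ref{words} gives $N\in X$. This is
the second implication in \eqref{goal}, and Theorem \ref{main} is proved.
\hfill$\qed$

\begin{rem}
The number $n_0$ obtained from the proof is enormous, and we have not
computed it. In particular the problem of describing $\cH_3$ remains open.
Our polytopes are not spanning and have no interior lattice points, so we
also leave open the characterization problem for these two classes.

Arithmetic conditions, however, appear immediately after Theorem \ref{deg2}.
For $a,b\in\N$ we have
\[1+at+bt^3\in\cH\quad\Longleftrightarrow\quad a+1\text{ divides }b.\]
Necessity is Lemma \ref{gap} with $k=1$. For sufficiency take the convex
hull of the unit vectors of $\R^6$, with respect to the lattice generated by
$\Z^6$ and $\frac1{1+a+b}(1,-1,a+1,-a-1,a+1,-a-1)$. So $2$ is the largest
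$d$ for which $\{h\in\cH:\deg h\leq d\}$ is the set of integer points of a
semialgebraic set.
\end{rem}

\end{document}
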